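\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Polynomial bounds for products of simplices]{Polynomial bounds for cubes and products of simplices in dense sets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Lyall and Magyar proved that dense subsets of the Euclidean space and of the integer lattice contain large dilates of any product of non-degenerate simplices. We obtain polynomial bounds in both results. If each factor lies in a lattice of sufficiently large dimension, then a subset of $\{0,\ldots,N-1\}^d$ with no dilated copy of the product has $O(N^{d-c})$ elements for some $c>0$. This applies, for instance, to squares in $\Z^{10}$. In the Euclidean space we show that a subset of the unit cube of measure $\delta$ contains all dilates of the product outside $O(\log(1/\delta))$ dyadic ranges of scales, which is optimal. The proof rests on the monotonicity of an entangled multilinear form, used by Durcik, Kova\v{c}, and Rimani\'{c} \cite{DKR18} in their work on corners. We bound all errors relative to the size of that form, so that its logarithm can serve as the energy.
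\end{abstract}

\maketitle

\section{Introduction}

Let $\X$ be either $\R$ or $\Z$, and write $|\cdot|$ for the Lebesgue or the counting measure on $\X^d$. A measurable set $A\subseteq\X^d$ has \emph{upper Banach density}
\[
\overline{\delta}(A):=\limsup_{N\to\infty}\sup_{x\in\X^d}\frac{|A\cap(x+[0,N)^d)|}{N^d}.
\]
A planar set with $\overline{\delta}(A)>0$ realizes every large distance \cite{Bou86,FM86,FKW90}, and Bourgain \cite{Bou86} extended this to non-degenerate simplices with $k$ vertices in $\R^k$. Magyar \cite{Mag08,Mag09} found analogs in the lattice, where a divisibility restriction on the side lengths is unavoidable.

This paper is about products of simplices. Fix $n\geq1$. For $1\leq i\leq n$ let $\Delta_i\subseteq\R^{d_i}$ consist of $k_i\geq2$ affinely independent points, and put
\[
P:=\Delta_1\times\cdots\times\Delta_n,\qquad d:=d_1+\cdots+d_n,\qquad K:=k_1\cdots k_n.
\]
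A \emph{copy of $\lambda P$} is a set $\Delta_1'\times\cdots\times\Delta_n'$, where each $\Delta_i'\subseteq\R^{d_i}$ is congruent to $\lambda\Delta_i$. Squares, cubes, and triangular prisms are the first examples. We work in one of the following two settings.
\begin{itemize}
\item \emph{The Euclidean setting:} $\X=\R$ and $d_i\geq k_i$ for each $i$.
\item \emph{The lattice setting:} $\X=\Z$, $\Delta_i\subseteq\Z^{d_i}$, and $d_i>2k_i(k_i-1)$ for each $i$.
\end{itemize}

Lyall and Magyar \cite{LM18,LM22} proved that a set of positive upper Banach density contains copies of $\lambda P$ for all large $\lambda$ in the Euclidean case, and for all large $\lambda$ of the form $q\sqrt{m}$, with a suitable fixed $q$, in the lattice case. Their argument uses a weak hypergraph regularity lemma and gives bounds of iterated exponential type. The correct dependence on the density has remained open. Singular integral estimates led to much better Euclidean bounds, first for boxes \cite{DK21,Kov22} and then in general. The strongest result known to us is due to Durcik and Stip\v{c}i\'{c}.

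\begin{theorem}[from \cite{DS22}]\label{thm:ds}
Let $d_i=k_i$ for each $i$. There exists $C=C(P)$ such that, if $0<\delta\leq1/2$ and $A\subseteq[0,1]^d$ has measure at least $\delta$, then $A$ contains a copy of $\lambda P$ for every $\lambda$ in some interval of length $\exp(-\delta^{-C})$.
\end{theorem}

More is known when $n=1$. The density of a set avoiding several well separated distances decays exponentially in their number \cite{Buk08,OV10}, and Castro-Silva \cite{CS23} proved a limiting statement of this kind for simplices. Recently Lott, Magyar, and Ponagandla \cite{LMP26} obtained a power saving for subsets of a high-dimensional grid with no similar copy of a given simplex. They deduced that a subset of the unit cube of measure $\delta$ contains a similar copy of size at least a power of $\delta$. For squares, Prendiville \cite{Pre15} proved the density bound $O((\log\log N)^{-c})$, already in $\Z^2$. We know of no earlier power saving for squares in any fixed dimension.

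Our two main results give polynomial bounds for every $n$. A \emph{dyadic number} is a number $2^j$ with $j\in\Z$.

\begin{theorem}\label{thm:lattice}
In the lattice setting there exists $C=C(P)$ with the following property. Let $0<\delta\leq1/2$ and let $A\subseteq\{0,\ldots,N-1\}^d$ satisfy $|A|\geq\delta N^d$. For all but at most $C\log(1/\delta)$ dyadic numbers $t\in[1,N]$ there is a positive integer $q\leq\min\{t,\delta^{-C}\}$ such that $A$ contains a copy of $\lambda P$ for every $\lambda\in[t,2t)$ with $\lambda^2/q^2\in\Z$.

In particular, there exist $c,C'>0$, depending only on $P$, such that every $A\subseteq\{0,\ldots,N-1\}^d$ with $|A|\geq C'N^{d-c}$ contains a copy of $\lambda P$ for some positive integer $\lambda$.
\end{theorem}

Thus $N^{10-c}$ points of $\{0,\ldots,N-1\}^{10}$ include the vertices of a square once $N$ is large, and the same holds for $n$-dimensional cubes in $\Z^{5n}$. For $n=1$ the power saving is the result of \cite{LMP26}, and we claim no improvement of the dimension there.

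\begin{theorem}\label{thm:euclid}
In the Euclidean setting there exists $C=C(P)$ with the following property. Let $0<\delta\leq1/2$ and let $A\subseteq[0,1]^d$ be a measurable set with $|A|\geq\delta$. For all but at most $C\log(1/\delta)$ dyadic numbers $t\leq1$, the set $A$ contains a copy of $\lambda P$ for every $\lambda\in[t,2t)$.
\end{theorem}

Consequently, the length $\exp(-\delta^{-C})$ in Theorem~\ref{thm:ds} can be replaced by a power of $\delta$. We also determine the order of the modulus in the lattice theorem of \cite{LM22}.

\begin{corollary}\label{cor:banach}
In the lattice setting, for every $0<\delta\leq1/2$ there is a positive integer $q\leq\exp(\delta^{-C(P)})$ such that each $A\subseteq\Z^d$ with $\overline{\delta}(A)>\delta$ contains a copy of $q\sqrt{m}P$ for all sufficiently large integers $m$.
\end{corollary}

The bounds in Theorem~\ref{thm:euclid} and Corollary~\ref{cor:banach} are optimal up to the values of the constants; see Proposition~\ref{prop:sharp}.

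We take our approach from Durcik, Kova\v{c}, and Rimani\'{c} \cite{DKR18}. Following Cook, Magyar, and Pramanik \cite{CMP17}, they compare the exact count of a pattern with a slightly blurred count and with a very blurred one. The differences between the last two are summed over all scales by means of an ``entangled'' form, which is a localized box norm. The decisive fact is that this form changes monotonically when the scale is refined in any one of its variables, so that its increments telescope. The dyadic version of this observation, which is the one we use, goes back to Kova\v{c} \cite{Kov12}.

In \cite{DKR18}, and later in \cite{DK21,Kov22,DS22}, the errors are bounded by Lebesgue norms of the indicator function, while the main term is a high power of $\delta$. This allows $\delta^{-C}$ exceptional scales. We bound every error by the entangled form itself, evaluated at finer scales and, in the lattice, on finer progressions. An exceptional scale then increases the form by a constant \emph{factor}, and this can happen only $O(\log(1/\delta))$ times.

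Let us state the estimate that achieves this. A \emph{modulus} is a positive integer in the lattice setting, and the number $1$ in the Euclidean setting. For a modulus $q$ and a dyadic number $t$, a \emph{$(q,t)$-cell} of $\R^{d_i}$ is a cube $t(v+[0,1)^{d_i})$ with $v\in\Z^{d_i}$. A $(q,t)$-cell of $\Z^{d_i}$ is a nonempty intersection of such a cube with a coset of $q\Z^{d_i}$. Cells of $\X^d$ are products of cells of the factors. We need two kinds of measures on $(\X^{d_i})^{k_i}$, whose points are written as $x_i=(x_i^1,\ldots,x_i^{k_i})$. The first is
\[
d\gamma_i^{q,t}(x_i):=\sum_{Q}|Q|^{1-k_i}\mathbf{1}_Q(x_i^1)\cdots\mathbf{1}_Q(x_i^{k_i})\,dx_i,
\]
where $Q$ runs over the $(q,t)$-cells. The second, $\mu_i^{q,\lambda}$, is the distribution of $(x+y^1,\ldots,x+y^{k_i})$, where $x$ is distributed according to the measure $|\cdot|$ and $(y^a)$ is a random labeled copy of $\lambda\Delta_i$ with $y^1=0$. In the Euclidean setting this copy is produced by a Haar random orthogonal transformation. In the lattice setting it is uniformly distributed among the copies that lie in $q\Z^{d_i}$.

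We call $(q,\lambda)$ \emph{admissible} if $q=1$ and $\lambda>0$ in the Euclidean setting, and if $\lambda^2/q^2$ is an integer not smaller than $m_0$ in the lattice setting. Here $m_0=m_0(P)$ is chosen so that Proposition~\ref{prop:siegel} below applies to every $\Delta_i$.

Given a Borel function $f\colon\X^d\to[0,1]$ with bounded support and measures $\nu_i$ on $(\X^{d_i})^{k_i}$, define
\[
\Lambda(\nu_1,\ldots,\nu_n):=\int\prod_{a_1=1}^{k_1}\cdots\prod_{a_n=1}^{k_n}f(x_1^{a_1},\ldots,x_n^{a_n})\,d\nu_1(x_1)\cdots d\nu_n(x_n)
\]
and
\[
\E(q,t):=\Lambda(\gamma_1^{q,t},\ldots,\gamma_n^{q,t}).
\]

\begin{theorem}\label{thm:analytic}
In either setting there exist a positive integer $L$ and a number $\eta>0$, depending only on $P$, for which the following is true. Let $f$ be as above, with $\int f>0$. Let $(q,\lambda)$ be admissible and let $t$ be the dyadic number with $\lambda\in[t,2t)$. If
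\begin{equation}\label{eq:regular}
\E(qb,2^{L-m}t)\leq(b2^m)^{\eta}\,\E(q,2^Lt)
\end{equation}
for all moduli $b$ and all integers $m\geq0$, then
\[
\big|\Lambda(\mu_1^{q,\lambda},\ldots,\mu_n^{q,\lambda})-\E(q,2^Lt)\big|\leq\frac12\E(q,2^Lt).
\]
\end{theorem}

The point is that $L$ and $\eta$ do not depend on the density of $f$. Hypotheses allowing slow polynomial growth at finer scales are familiar from the study of simplices in fractal sets \cite{IM23}, where they concern the density itself. Multiplicative increments of box-type norms appear, in a different context, in the work of Kelley, Lovett, and Meka \cite{KLM24}.

Theorem~\ref{thm:analytic} is proved in Section~\ref{sec:analytic}. In Section~\ref{sec:comb} we show that \eqref{eq:regular} holds at most scales and deduce the main results. Section~\ref{sec:remarks} discusses optimality and the limits of the method.

\section{The analytical part: Proof of Theorem~\ref{thm:analytic}}\label{sec:analytic}

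We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ that depends only on $P$ and the dimensions $d_i$. The Euclidean norm is denoted by $\|\cdot\|$ and the $\textup{L}^p$-norm by $\|\cdot\|_p$. A \emph{test function} is a Borel function with values in $[0,1]$ and bounded support. For a measure $\nu$ on $(\X^{d_i})^{k}$ put
\[
\nu(h_1,\ldots,h_k):=\int h_1(x^1)\cdots h_k(x^k)\,d\nu(x),\qquad \nu(h):=\nu(h,\ldots,h).
\]
Every marginal of $\gamma_i^{q,t}$ and of $\mu_i^{q,\lambda}$ is the measure $|\cdot|$. For these measures H\"older's inequality gives, with $k=k_i$,
\begin{equation}\label{eq:holder}
|\nu(h_1,\ldots,h_k)|\leq\|h_1\|_k\cdots\|h_k\|_k.
\end{equation}
If $E$ is the operator of averaging over $(q,t)$-cells, then $\gamma_i^{q,t}(h)=\|Eh\|_k^k$ for $h\geq0$.

Although the variables in $\Lambda$ are entangled, they can be treated one at a time. For each $j$ we have
\begin{equation}\label{eq:slice}
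\Lambda(\nu_1,\ldots,\nu_n)=\int\nu_j(h)\prod_{i\neq j}d\nu_i(x_i),\qquad
h(z):=\prod_{(a_i)_{i\neq j}}f(x_1^{a_1},\ldots,z,\ldots,x_n^{a_n}),
\end{equation}
where $z$ occupies the $j$-th place. For fixed $(x_i)_{i\neq j}$ the function $h$ is a test function. Hence an inequality that is \emph{linear} in quantities of the form $\nu_j(h)$ can be integrated against positive measures in the other variables. All of our estimates will be put in this shape.

The first lemma is the counterpart of the telescoping identity from \cite[Section~2]{DKR18}.

\begin{lemma}\label{lem:monotone}
Suppose that $q$ divides $q'$ and $t'\leq t$. Let $E$ and $E'$ be the averaging operators over the $(q,t)$-cells and the $(q',t')$-cells of $\X^{d_j}$, and let $k=k_j$. Then every test function $h$ satisfies
\begin{equation}\label{eq:convex}
\|E'h-Eh\|_k^k\leq\gamma_j^{q',t'}(h)-\gamma_j^{q,t}(h).
\end{equation}
Consequently, $\Lambda$ does not decrease when its $j$-th argument $\gamma_j^{q,t}$ is replaced by $\gamma_j^{q',t'}$. Moreover, if each $\nu_i$ is one of the measures $\gamma_i^{q_i,t_i}$, $\mu_i^{q_i,\lambda_i}$, then
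\begin{equation}\label{eq:bounds}
\Lambda(\nu_1,\ldots,\nu_n)\leq\int f,\qquad\text{while}\qquad
\E(q,t)\geq\sum_{Q}|Q|\Big(\frac1{|Q|}\int_Qf\Big)^K,
\end{equation}
the sum being taken over the $(q,t)$-cells of $\X^d$.
\end{lemma}

\begin{proof}
For $u,v\geq0$ we have
\[
u^k\geq v^k+kv^{k-1}(u-v)+|u-v|^k.
\]
If $u\geq v$, this follows from the binomial theorem. If $u<v$, it follows from Taylor's formula, since $k(k-1)\int_u^v(s-u)s^{k-2}ds\geq(k-1)(v-u)^k$. Substitute $u=E'h$, $v=Eh$, and integrate. The middle term has integral zero on each $(q,t)$-cell, and we obtain \eqref{eq:convex}. Monotonicity of $\Lambda$ now follows from \eqref{eq:slice}.

For the first bound in \eqref{eq:bounds}, discard all factors of $f$ but one. For the second, note that a cell $Q=Q_1\times\cdots\times Q_n$ contributes $|Q|$ times the average of the product in $\Lambda$ over $x_i\in Q_i^{k_i}$. Averaging in $x_n$ first produces a $k_n$-th power. By Jensen's inequality, the whole average is therefore at least the $k_n$-th power of the mean, over $z\in Q_n$, of the analogous average for the function $f(\cdot,z)$ of $n-1$ variables. Induction on $n$ and Jensen's inequality in $z$ complete the proof.
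\end{proof}

Until the proof of Theorem~\ref{thm:analytic} itself we deal with a single simplex $\Delta=\{v^1,\ldots,v^k\}$ and omit the index $i$. In particular, $d$ temporarily stands for $d_i$. In the lattice setting we use the following known lower bound. For $k=2$ it is the classical estimate for sums of five or more squares. In general it comes from the work of Siegel \cite{Sie35}, Raghavan \cite{Rag59}, and Kitaoka \cite{Kit86}, and it is used in this form in \cite{Mag09,LM22}.

\begin{proposition}\label{prop:siegel}
Let $v^1,\ldots,v^k\in\Z^d$ be affinely independent. Assume that $k=2$ and $d\geq5$, or that $k\geq3$ and $d\geq2k+3$. There exist $m_0\geq1$ and $c>0$ such that, for each integer $m\geq m_0$, there are at least $c\,m^{(k-1)(d-k)/2}$ tuples $(y^1,\ldots,y^k)\in(\Z^d)^k$ with $y^1=0$ and $\|y^a-y^{a'}\|^2=m\|v^a-v^{a'}\|^2$ for all $a,a'$.
\end{proposition}

The assumption $d>2k(k-1)$ implies these conditions on the dimension.

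Let $(q,\lambda)$ be admissible, let $t$ be dyadic with $\lambda\in[t,2t)$, and write $\mu=\mu^{q,\lambda}$. A \emph{level} is a pair $s=(b,m)$ consisting of a modulus and an integer. Its \emph{height} is
\[
H(s):=b\,2^{\max\{m,0\}}.
\]
The cells of level $s$ are the $(qb,2^{-m}t)$-cells. We write $E_s$ for the corresponding averaging operator and put $\gamma_s:=\gamma^{qb,2^{-m}t}$.

The next lemma compares the exact count with a slightly blurred one. No Lebesgue norm of $h$ appears on its right-hand side, only norms of averages of $h$.

\begin{lemma}\label{lem:smoothing}
There exists $\theta\in(0,1]$, and for each $\varepsilon\in(0,1)$ there exists a level $s_\varepsilon=(b_\varepsilon,m_\varepsilon)$ with $m_\varepsilon\geq0$, all independent of $q$ and $\lambda$, with the following property. For every admissible $(q,\lambda)$ there are weights $w_s\geq0$, indexed by the levels $s=(b,m)$ with $m\geq0$, such that
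\begin{equation}\label{eq:weights}
\sum_sw_sH(s)^\theta\leq\varepsilon
\end{equation}
and such that every test function $h$ satisfies
\begin{equation}\label{eq:smoothing}
|\mu(h)-\mu(E_{s_\varepsilon}h)|\leq\varepsilon\gamma_{s_\varepsilon}(h)+\sum_sw_s\gamma_s(h).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:smoothing} in the Euclidean setting]
The source of decay is the same as in \cite{Bou86}. After a dyadic dilation we may assume that $t=1$. Write $E_m$ for $E_{(1,m)}$. We claim that, for $m\geq0$,
\begin{equation}\label{eq:decay}
|\mu(h_1-E_mh_1,h_2,\ldots,h_k)|\lesssim2^{-m/k}\|h_1\|_k\cdots\|h_k\|_k,
\end{equation}
and likewise with the difference in any other place. By relabeling it is enough to treat the first place.

Translate $\Delta$ so that $v^k=0$, and let $V$ be the orthogonal complement of $v^2,\ldots,v^k$. Then $\dim V=d-k+2\geq2$. The orthogonal group of $V$ fixes $v^2,\ldots,v^k$, and the orbit of $\lambda v^1$ under this group is a sphere of radius comparable to $1$ in a translate of $V$. Its normalized surface measure $\sigma$ satisfies $|\widehat\sigma(\xi)|\lesssim(1+\|\pi_V\xi\|)^{-1/2}$, where $\pi_V$ is the orthogonal projection onto $V$. Define
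\[
\mathcal{A}g(x,U):=\int g(x+Uy)\,d\sigma(y),\qquad (x,U)\in\R^d\times\textup{O}(d).
\]
Invariance of the Haar measure and H\"older's inequality give
\[
|\mu(g,h_2,\ldots,h_k)|=\Big|\iint\mathcal{A}g(x,U)\prod_{a=2}^kh_a(x+\lambda Uv^a)\,dx\,dU\Big|
\leq\|\mathcal{A}g\|_k\prod_{a=2}^k\|h_a\|_k.
\]
Since $\dim V\geq2$, the function $\|\pi_V\xi\|^{-1}$ is integrable on the unit sphere. Therefore, by Plancherel's theorem,
\[
\|\mathcal{A}g\|_2^2\lesssim\int\frac{|\widehat g(\xi)|^2}{1+\|\xi\|}\,d\xi\lesssim\|g\|_2\|g\|_{\textup{H}^{-1}}.
\]
If $E_mg=0$, then the Poincar\'e inequality on cubes gives
\[
\Big|\int g\varphi\Big|=\Big|\int g\,(\varphi-E_m\varphi)\Big|\lesssim2^{-m}\|g\|_2\|\nabla\varphi\|_2
\]
for $\varphi\in\textup{H}^1$, so $\|g\|_{\textup{H}^{-1}}\lesssim2^{-m}\|g\|_2$. Thus $\mathcal{A}(I-E_m)$ has norm $O(2^{-m/2})$ on $\textup{L}^2$. Its norm on $\textup{L}^\infty$ is at most $2$. The Riesz--Thorin theorem gives the bound $O(2^{-m/k})$ on $\textup{L}^k$, which proves \eqref{eq:decay}.

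Now put $u_m=E_mh$. We have $u_{m+1}-u_m=(I-E_m)u_{m+1}$ and $\|u_m\|_k\leq\|u_{m+1}\|_k$. Replacing one argument at a time and using \eqref{eq:decay}, we get
\[
|\mu(u_{m+1})-\mu(u_m)|\lesssim2^{-m/k}\|u_{m+1}\|_k^k.
\]
Since $u_m\to h$ in $\textup{L}^k$, summation and \eqref{eq:holder} yield
\[
|\mu(h)-\mu(u_{m_\varepsilon})|\lesssim\sum_{m>m_\varepsilon}2^{-m/k}\gamma_{(1,m)}(h).
\]
It remains to take $\theta=1/(2k)$ and $s_\varepsilon=(1,m_\varepsilon)$ with $m_\varepsilon$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smoothing} in the lattice setting]
All forms in \eqref{eq:smoothing} split into sums over the cosets $r+q\Z^d$. The map $x\mapsto(x-r)/q$ identifies such a coset with $\Z^d$ and turns $\mu^{q,\lambda}$ into $\mu^{1,\lambda/q}$. It sends each cell of level $(b,m)$ to a subset of a coset of $b\Z^d$, of diameter at most $\sqrt d\,2^{-m}\lambda/q$. These are the only properties of the cells used below, and the weights will depend only on $\lambda/q$. We may thus assume that $q=1$, so that $\lambda^2\geq m_0$ is an integer.

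Let $\omega$ run over the $R=k(k-1)/2$ pairs $(a,a')$ with $a<a'$. Write $x^\omega=x^a-x^{a'}$ and $\ell_\omega=\|v^a-v^{a'}\|^2$. For $\alpha=(\alpha_\omega)\in(\R/\Z)^R$ define
\[
\Phi_\alpha(x):=\lambda^{-d(k-1)}\prod_\omega e^{-\pi\|x^\omega\|^2/\lambda^2+2\pi\ii\alpha_\omega\|x^\omega\|^2},\qquad
S_\alpha(h):=\sum_{x\in(\Z^d)^k}\Phi_\alpha(x)\prod_{a=1}^kh(x^a).
\]
Integrating $S_\alpha(h)$ against $\prod_\omega e^{-2\pi\ii\alpha_\omega\lambda^2\ell_\omega}$ selects the copies of $\lambda\Delta$. On these copies the Gaussian weight is the constant $\prod_\omega e^{-\pi\ell_\omega}$. By Proposition~\ref{prop:siegel} there are $\gtrsim\lambda^{d(k-1)-2R}$ copies with a given first vertex. Hence, for test functions $h$ and $u$,
\begin{equation}\label{eq:circle}
|\mu(h)-\mu(u)|\lesssim\lambda^{2R}\int_{(\R/\Z)^R}|S_\alpha(h)-S_\alpha(u)|\,d\alpha.
\end{equation}

By Dirichlet's theorem we can write, in a measurable way,
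\[
\alpha_\omega=\frac{p_\omega}{b_\omega}+\beta_\omega,\qquad\gcd(p_\omega,b_\omega)=1,\qquad1\leq b_\omega\leq\lambda,\qquad|\beta_\omega|\leq\frac1{b_\omega\lambda}.
\]
Put $Y_\omega:=b_\omega(1+\lambda^2|\beta_\omega|)$ and $Y=Y(\alpha):=\max_\omega Y_\omega$. For $y\geq1$, the set of $\alpha_\omega$ with $Y_\omega\leq y$ has measure at most $\sum_{b\leq y}b\cdot2y/(b\lambda^2)\leq2y^2/\lambda^2$. Therefore
\begin{equation}\label{eq:arcs}
\lambda^{2R}\,|\{\alpha:Y(\alpha)\leq y\}|\leq(2y^2)^R.
\end{equation}

We will prove two estimates. The first is
\begin{equation}\label{eq:weyl}
|S_\alpha(u)|\lesssim Y^{-d/2}\|u\|_k^k
\end{equation}
for every test function $u$. The second says that, if $s=(b,m)$ with $m\geq0$ and every $b_\omega$ divides $b$, then
\begin{equation}\label{eq:freeze}
|S_\alpha(h)-S_\alpha(E_sh)|\lesssim Y2^{-m}\gamma_s(h).
\end{equation}

For \eqref{eq:weyl} we begin with a standard theta function computation, as in \cite{MSW02}. Let $z_\omega:=\lambda^{-2}-2\ii\beta_\omega$. Expanding $e^{2\pi\ii p_\omega y^2/b_\omega}$ into characters modulo $b_\omega$ and using Poisson summation, we obtain
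\[
\sum_{y\in\Z}e^{-\pi y^2/\lambda^2+2\pi\ii(\alpha_\omega y^2-\xi y)}
=z_\omega^{-1/2}\sum_{l\in\Z}G(l)\,e^{-\pi(\xi-l/b_\omega)^2/z_\omega},
\]
where the $G(l)$ are normalized Gauss sums and $|G(l)|\leq(2/b_\omega)^{1/2}$. We have
\[
|z_\omega|\gtrsim\lambda^{-2}(1+\lambda^2|\beta_\omega|),\qquad
\operatorname{Re}\frac1{z_\omega}=\frac{\lambda^2}{1+4\lambda^4\beta_\omega^2}\geq\frac{b_\omega^2}{5}.
\]
Thus the sum is $O(\lambda Y_\omega^{-1/2})$, uniformly in $\xi$. It follows that convolution with the kernel $e^{-\pi\|y\|^2/\lambda^2+2\pi\ii\alpha_\omega\|y\|^2}$ has norm $O(\lambda^dY_\omega^{-d/2})$ on $\ell^2(\Z^d)$. For $k=2$ this is already \eqref{eq:weyl}.

For $k\geq3$, relabel the vertices so that $Y=Y_{(1,2)}$, and put $W(y)=e^{-\pi\|y\|^2/\lambda^2}$. Fix $x^3,\ldots,x^k$. Every factor of $\Phi_\alpha$ that involves exactly one of $x^1,x^2$ can be absorbed into $u(x^1)$ or $u(x^2)$. Both resulting functions are bounded in absolute value by $u\,W(\cdot-x^3)$. Applying the convolution bound to the sum in $x^1,x^2$ and using $W^2\leq W$, we get
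\[
|S_\alpha(u)|\lesssim Y^{-d/2}\lambda^{-d(k-2)}\sum_{y,x^3,\ldots,x^k}u(y)^2\,W(y-x^3)\,u(x^3)\prod_{a=4}^ku(x^a)W(x^a-x^3).
\]
For fixed differences $y-x^3$ and $x^a-x^3$, H\"older's inequality in $x^3$ gives $\|u\|_k^k$. Each of the $k-2$ factors $W$ has sum $O(\lambda^d)$. This proves \eqref{eq:weyl}.

We turn to \eqref{eq:freeze}. Let $B$ be a product of $k$ cells of level $s$. On $B$ the factors $e^{2\pi\ii p_\omega\|x^\omega\|^2/b_\omega}$ are constant, so $\Phi_\alpha$ agrees there with a unimodular multiple of
\[
\Psi(x):=\lambda^{-d(k-1)}\exp\Big(-\pi\sum_\omega z_\omega\|x^\omega\|^2\Big),\qquad x\in(\R^d)^k.
\]
Write $\rho(x)^2=\sum_\omega\|x^\omega\|^2$. Since $|z_\omega|\leq2Y/\lambda^2$, we have
\[
\|\nabla\Psi\|\lesssim\lambda^{-d(k-1)}\,Y\lambda^{-2}\rho\,e^{-\pi\rho^2/\lambda^2}.
\]
The diameter of $B$ is $O(2^{-m}\lambda)$, and in particular $\rho$ varies by $O(\lambda)$ on the convex hull of $B$. So, for any $x\in B$, the oscillation of $\Phi_\alpha$ on $B$ is
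\[
\lesssim Y2^{-m}\lambda^{-d(k-1)}e^{-\rho(x)^2/\lambda^2}.
\]
With $u=E_sh$, the nonnegative functions $\prod_ah(x^a)$ and $\prod_au(x^a)$ have the same sum over $B$. Consequently,
\[
|S_\alpha(h)-S_\alpha(u)|\lesssim Y2^{-m}\lambda^{-d(k-1)}\sum_xe^{-\rho(x)^2/\lambda^2}\prod_{a=1}^ku(x^a)\lesssim Y2^{-m}\|u\|_k^k.
\]
The last step is H\"older's inequality in $x^1$, for fixed differences $x^a-x^1$. This proves \eqref{eq:freeze}.

To each $\alpha$ we now attach the level $s(\alpha)=(\prod_\omega b_\omega,m)$, where $m$ is the least integer with $2^m\geq Y^{1+d/2}$. From \eqref{eq:freeze} and \eqref{eq:weyl} we obtain
\begin{equation}\label{eq:tail}
|S_\alpha(h)|\lesssim Y^{-d/2}\gamma_{s(\alpha)}(h),\qquad H(s(\alpha))\leq2Y^{R+1+d/2}.
\end{equation}
Take a positive integer $Y_0$, let $s_\varepsilon=(Y_0!,m_\varepsilon)$, and apply \eqref{eq:circle} with $u=E_{s_\varepsilon}h$. Where $Y\leq Y_0$ we use \eqref{eq:freeze} with $s=s_\varepsilon$. Where $Y>Y_0$ we bound $S_\alpha(u)$ by \eqref{eq:weyl} and $S_\alpha(h)$ by \eqref{eq:tail}. Recall that $d/2\geq2R+1/2$. Splitting the range $Y>Y_0$ dyadically and using \eqref{eq:arcs}, we find
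\[
|\mu(h)-\mu(u)|\lesssim\big(Y_0^{2R+1}2^{-m_\varepsilon}+Y_0^{-1/2}\big)\gamma_{s_\varepsilon}(h)+\sum_sw_s'\gamma_s(h),
\]
where
\[
w_s':=\lambda^{2R}\int_{\{Y>Y_0,\ s(\alpha)=s\}}Y^{-d/2}\,d\alpha.
\]
Define $\theta$ by $\theta(R+1+d/2)=1/4$. Then \eqref{eq:tail} and \eqref{eq:arcs} give
\[
\sum_sw_s'H(s)^\theta\lesssim\lambda^{2R}\int_{\{Y>Y_0\}}Y^{-2R-1/4}\,d\alpha\lesssim Y_0^{-1/4}.
\]
The lemma follows on choosing first $Y_0$ and then $m_\varepsilon$ large in terms of $\varepsilon$.
\end{proof}

Next we pass from the slightly blurred count to the very blurred one. For an integer $L\geq1$ let $o$ denote the level $(1,-L)$. Note that $H(o)=1$.

\begin{lemma}\label{lem:compare}
In the notation of Lemma~\ref{lem:smoothing}, every test function $h$ satisfies
\[
|\mu(h)-\gamma_o(h)|\leq\big(k\varepsilon+C2^{-L}\big)\gamma_{s_\varepsilon}(h)+\varepsilon^{1-k}\big(\gamma_{s_\varepsilon}(h)-\gamma_o(h)\big)+\sum_sw_s\gamma_s(h),
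\]
where $C$ depends only on $\Delta$ and $d$.
\end{lemma}

\begin{proof}
Put $u=E_{s_\varepsilon}h$ and $v=E_oh$, so that $\|v\|_k\leq\|u\|_k$. By \eqref{eq:holder}, the inequality between the arithmetic and geometric means, and \eqref{eq:convex},
\begin{align*}
|\mu(u)-\mu(v)|\leq k\|u-v\|_k\|u\|_k^{k-1}
&\leq(k-1)\varepsilon\|u\|_k^k+\varepsilon^{1-k}\|u-v\|_k^k\\
&\leq(k-1)\varepsilon\gamma_{s_\varepsilon}(h)+\varepsilon^{1-k}\big(\gamma_{s_\varepsilon}(h)-\gamma_o(h)\big).
\end{align*}
Let $Z$ be the set of points within distance $\lambda\operatorname{diam}\Delta$ of the boundary of a dyadic cube of side $2^Lt$. Since $\lambda<2t$, and $q\leq\lambda$ in the lattice setting, $Z$ occupies a proportion $O(2^{-L})$ of each cell of level $o$. For $x$ in the support of $\mu$, either all points $x^a$ lie in one such cell, or they all lie in $Z$. In both cases
\[
\Big|\prod_{a=1}^kv(x^a)-v(x^1)^k\Big|\leq\sum_{a=1}^k(v^k\mathbf{1}_Z)(x^a).
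\]
Integrating with respect to $\mu$ and recalling that $v$ is constant on the cells of level $o$, we obtain
\[
|\mu(v)-\gamma_o(h)|\leq k\int_Zv^k\lesssim2^{-L}\gamma_o(h)\leq2^{-L}\gamma_{s_\varepsilon}(h).
\]
Adding these two estimates to \eqref{eq:smoothing} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
We restore the index $i$ and let $\theta$ be the smallest of the $n$ exponents given by Lemma~\ref{lem:smoothing}. Assume that \eqref{eq:regular} holds for some $L\geq1$ and $0<\eta\leq\theta$, to be chosen later. Put $\E_0:=\E(q,2^Lt)$, which is positive by \eqref{eq:bounds}. We only consider levels $(b,m)$ with $m\geq-L$, whose cells refine those of level $o$. For $0\leq j\leq n$ define
\[
F_j(s_1,\ldots,s_j):=\frac1{\E_0}\Lambda\big(\gamma_{1,s_1},\ldots,\gamma_{j,s_j},\mu_{j+1}^{q,\lambda},\ldots,\mu_n^{q,\lambda}\big)
\]
and
\[
D_j:=\sup_{s_1,\ldots,s_j}\frac{|F_j(s_1,\ldots,s_j)-1|}{\big(H(s_1)\cdots H(s_j)\big)^\theta}.
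\]
These numbers are finite by \eqref{eq:bounds}, and our goal is $D_0\leq1/2$.

First consider $j=n$. Let $s_i=(b_i,m_i)$ and $H=H(s_1)\cdots H(s_n)$. The level $(b_1\cdots b_n,\max_im_i)$ refines every $s_i$. Hence Lemma~\ref{lem:monotone} and \eqref{eq:regular} give
\[
1\leq F_n(s_1,\ldots,s_n)\leq2^{\eta L}H^\eta.
\]
Concavity gives $H^\eta\leq1+(\eta/\theta)H^\theta$, and so
\begin{equation}\label{eq:base}
D_n\leq2^{\eta L}(1+\eta/\theta)-1.
\end{equation}

Now let $1\leq j\leq n$ and fix $s_1,\ldots,s_{j-1}$. Abbreviate
\[
F(s):=F_j(s_1,\ldots,s_{j-1},s),\qquad G:=\big(H(s_1)\cdots H(s_{j-1})\big)^\theta\geq1,
\]
so that $|F(s)-1|\leq D_jGH(s)^\theta$. Apply Lemma~\ref{lem:compare} for the simplex $\Delta_j$ to the function $h$ from \eqref{eq:slice}, and integrate in the remaining variables. The measures in those variables are positive and the weights do not depend on $h$. With $k=k_j$ we obtain
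\[
|F_{j-1}(s_1,\ldots,s_{j-1})-F(o)|\leq\big(k\varepsilon+C2^{-L}\big)F(s_\varepsilon)+\varepsilon^{1-k}\big(F(s_\varepsilon)-F(o)\big)+\sum_sw_sF(s).
\]
The terms here satisfy
\begin{gather*}
|F(o)-1|\leq D_jG,\qquad F(s_\varepsilon)\leq1+D_jGH(s_\varepsilon)^\theta,\\
F(s_\varepsilon)-F(o)\leq2D_jGH(s_\varepsilon)^\theta,\qquad\sum_sw_sF(s)\leq\varepsilon(1+D_jG),
\end{gather*}
the last bound being a consequence of \eqref{eq:weights}. Dividing by $G$ and taking the supremum, we conclude that
\begin{equation}\label{eq:step}
D_{j-1}\leq C_0(\varepsilon+2^{-L})+C_1(\varepsilon)D_j\qquad\text{for every }\varepsilon\in(0,1).
\end{equation}
Here $C_0\geq1$ depends only on $P$, and $C_1(\varepsilon)\geq1$ depends only on $P$ and $\varepsilon$. Neither depends on $L$ or $\eta$.

Finally, we choose the parameters. Let $\kappa_0=1/2$ and define recursively
\[
\varepsilon_j=\frac{\kappa_{j-1}}{3C_0},\qquad\kappa_j=\frac{\kappa_{j-1}}{3C_1(\varepsilon_j)},\qquad1\leq j\leq n.
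\]
Take $L$ with $C_02^{-L}\leq\kappa_n/3$. Then take $\eta\in(0,\theta]$ so small that the right-hand side of \eqref{eq:base} is at most $\kappa_n$. By \eqref{eq:step} with $\varepsilon=\varepsilon_j$, the bound $D_j\leq\kappa_j$ implies $D_{j-1}\leq\kappa_{j-1}$. Therefore $D_0\leq1/2$.
\end{proof}

\section{The combinatorial part: Proofs of Theorems~\ref{thm:lattice} and \ref{thm:euclid}}\label{sec:comb}

We need a discrete form of the rising sun lemma. Let $T$ be a dyadic number, let $\eta>0$, and let $\phi$ be a positive function on the dyadic numbers $\tau\leq T$. Call $\tau$ \emph{regular} if
\[
\phi(2^{-m}\tau)\leq2^{\eta m}\phi(\tau)\qquad\text{for all integers }m\geq0.
\]

\begin{lemma}\label{lem:sun}
If $\phi$ is nonincreasing and $\sup\phi\leq M\inf\phi$, then at most $\eta^{-1}\log_2M$ dyadic numbers $\tau\leq T$ fail to be regular.
\end{lemma}

\begin{proof}
Let $\tau_1$ be the largest irregular number, and let $m_1\geq1$ witness its irregularity. Let $\tau_2$ be the largest irregular number not exceeding $2^{-m_1}\tau_1$, with a witness $m_2$, and continue in this way. After $r$ steps, monotonicity gives
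\[
2^{\eta(m_1+\cdots+m_r)}\leq\prod_{l=1}^r\frac{\phi(2^{-m_l}\tau_l)}{\phi(\tau_l)}\leq M.
\]
Thus the process stops. The intervals $(2^{-m_l}\tau_l,\tau_l]$ cover all irregular numbers, and together they contain $\sum_lm_l\leq\eta^{-1}\log_2M$ dyadic numbers.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:lattice} and \ref{thm:euclid}]
Let $L$ and $\eta$ be given by Theorem~\ref{thm:analytic}. In the lattice setting let $T$ be the least dyadic number with $T\geq N$. In the Euclidean setting let $T=1$, and remove a null set from $A$ so that it becomes a Borel subset of $[0,1)^d$. In both cases $A$ lies in a single $(1,T)$-cell, and its density there is at least $2^{-d}\delta\geq\delta^{d+1}$.

Put $f=\mathbf{1}_A$ and $M=\delta^{-(d+1)K}$. By Lemma~\ref{lem:monotone}, for every modulus $q$ and every dyadic $\tau\leq T$,
\[
M^{-1}T^d\leq\E(1,T)\leq\E(q,\tau)\leq T^d.
\]
Define
\[
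\phi(\tau):=\max_qq^{-\eta}\E(q,\tau).
\]
The maximum is attained at some modulus $q\leq M^{1/\eta}$, and it lies between $M^{-1}T^d$ and $T^d$. Each function $\E(q,\cdot)$ is nonincreasing, and hence so is $\phi$. Thus Lemma~\ref{lem:sun} applies.

Call a dyadic number $t$ \emph{good} if $2^Lt\leq T$, the number $2^Lt$ is regular, and, in the lattice setting, $t\geq m_0^{1/2}M^{1/\eta}$. Among the dyadic numbers $t\in[1,N]$ in the lattice setting, or $t\leq1$ in the Euclidean setting, all but $O(1+\log M)=O(\log(1/\delta))$ are good.

Let $t$ be good, put $\tau=2^Lt$, and let $q$ attain the maximum in the definition of $\phi(\tau)$. For every modulus $b$ and every $m\geq0$,
\[
\E(qb,2^{-m}\tau)\leq(qb)^\eta\phi(2^{-m}\tau)\leq(qb2^m)^\eta\phi(\tau)=(b2^m)^\eta\E(q,\tau),
\]
which is \eqref{eq:regular}. Take any $\lambda\in[t,2t)$, with $\lambda^2/q^2\in\Z$ in the lattice setting. In that setting $q\leq M^{1/\eta}\leq m_0^{-1/2}t$, so $q\leq\min\{t,\delta^{-C}\}$ and $\lambda^2/q^2\geq m_0$. Hence $(q,\lambda)$ is admissible, and Theorem~\ref{thm:analytic} yields
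\begin{equation}\label{eq:positive}
\Lambda(\mu_1^{q,\lambda},\ldots,\mu_n^{q,\lambda})\geq\frac12\E(q,\tau)>0.
\end{equation}
The integrand on the left is nonzero only at copies of $\lambda P$ contained in $A$. This proves Theorem~\ref{thm:euclid} and the first part of Theorem~\ref{thm:lattice}.

For the second part, let $A\subseteq\{0,\ldots,N-1\}^d$ be a nonempty set containing no copy of $\lambda P$ for any positive integer $\lambda$. Apply the first part with $\delta=\min\{|A|N^{-d},1/2\}$. If $q\leq t$, then $[t,2t)$ contains a multiple of $q$. So every dyadic $t\in[1,N]$ is exceptional, and $\log_2N\leq C\log(1/\delta)$. This gives $|A|\leq2\delta N^d\leq2N^{d-c}$ for some $c=c(P)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:banach}]
Let $C$ be the constant from Theorem~\ref{thm:lattice} and take $q=\lfloor\delta^{-C}\rfloor!\leq\exp(\delta^{-2C})$. Suppose that $A$ contains no copy of $q\sqrt mP$ for infinitely many $m$. Among these values $q\sqrt m$ choose $\lambda_1,\ldots,\lambda_J$ in distinct intervals $[t,2t)$ with $t$ dyadic, where $J>C\log(1/\delta)$. There is a lattice cube of side $N\geq\max_j\lambda_j$ in which $A$ has density at least $\delta$. Apply Theorem~\ref{thm:lattice} in that cube. One of the $J$ intervals is not exceptional, and its modulus divides $q$. So $A$ contains a copy of the corresponding $\lambda_jP$, which is a contradiction.
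\end{proof}

\section{Remarks on optimality and possible generalizations}\label{sec:remarks}

Let $\lambda_1,\ldots,\lambda_J\in(0,1]$ lie in distinct intervals $[t,2t)$ with $t$ dyadic. By Theorem~\ref{thm:euclid}, a measurable subset of $[0,1]^d$ with no copy of any $\lambda_jP$ has measure at most $2e^{-J/C}$. The first part of the next proposition shows that exponential decay is the correct order for every such choice of scales. The second part concerns Corollary~\ref{cor:banach}. Both constructions are standard.

\begin{proposition}\label{prop:sharp}
There exists $c=c(P)>0$ for which the following statements hold.
\begin{itemize}
\item[(a)] For any $\lambda_1,\ldots,\lambda_J>0$, some measurable subset of $[0,1]^d$ of measure at least $c^J$ contains no copy of any $\lambda_jP$.
\item[(b)] If $\delta$ is sufficiently small, then every $q$ with the property in Corollary~\ref{cor:banach} satisfies $q\geq\exp(c\delta^{-1/d})$.
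\end{itemize}
\end{proposition}

\begin{proof}
Let $r$ be the distance between two fixed distinct points of $P$.

(a) The union $B$ of the open balls of radius $1/2$ centered at the points of $2\Z^d$ avoids the distance $1$ and has some density $c_d>0$. Translate the periodic sets $r\lambda_jB$ independently and uniformly at random, and intersect them with each other and with $[0,1]^d$. The resulting set avoids every distance $r\lambda_j$, and its expected measure is $c_d^J$.

(b) Here $r^2$ is an integer. For a prime $p<\delta^{-1/d}$, the set $p\Z^d$ has density greater than $\delta$. It therefore contains a copy of $q\sqrt mP$ for some $m$ coprime to $p$, which forces $p\mid qr^2$. Thus $qr^2$ is divisible by all primes below $\delta^{-1/d}$, and Chebyshev's estimate completes the proof.
\end{proof}

Theorem~\ref{thm:euclid} also has a planar consequence. Kova\v{c} and Predojevi\'{c} \cite{KP24} showed that planar sets of positive upper Banach density contain all large dilates of the hypercube graph, that is, $2^n$ distinct points
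\[
x+\sum_{i\in I}u_i,\quad I\subseteq\{1,\ldots,n\},\qquad\text{with }\|u_1\|=\cdots=\|u_n\|=\lambda.
\]
If $A\subseteq[0,1]^2$ has measure at least $\delta$, then so does the set of $(z_1,\ldots,z_n)\in[-n,n]^{2n}$ with $z_1+\cdots+z_n\in A$. Rescale this set to the unit cube and apply \eqref{eq:positive} with unit segments $\Delta_i\subseteq\R^2$. The configurations in which two of the $2^n$ points coincide have measure zero. We conclude that $A$ contains the hypercube graph for all $\lambda\leq1$ outside $O(\log(1/\delta))$ dyadic ranges, with a constant depending on $n$.

Several questions remain. The exponent $c$ in Theorem~\ref{thm:lattice} is very small, and we have not determined its best value. The condition $d_i>2k_i(k_i-1)$ is used only in Proposition~\ref{prop:siegel} and in the lattice case of Lemma~\ref{lem:smoothing}, so an improvement of that lemma would lower the dimension directly. The method gives nothing for squares in $\Z^2$.

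Our results pass to all subsets of products of simplices, but they do not extend to arbitrary configurations. Cartesian powers of Behrend's set \cite{Beh46} have $N^{d-o(1)}$ elements and contain no three equally spaced collinear points. What our proof needs is a blurred count that increases under refinement in each variable separately. It would be interesting to know which other configurations admit such a count, and which ones admit a power saving.

\end{document}
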